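\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts, amsthm, amssymb, amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{prob}{Problem}

\def\ind{\operatorname{ind}}
\def\St{\operatorname{St}}
\def\cl{\operatorname{cl}}
\def\dom{\operatorname{dom}}

\begin{document}

\title{Metrizable Groups with an Arbitrary Gap between Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved in ZFC that, whenever $0\le m\le n\le\infty$, there exists a
metrizable Abelian group $G$ with $\ind G=m$ and $\dim G=n$. A strongly
infinite-dimensional complete metric space is constructed whose free Abelian
group with the Graev metric has dimension $\ind$ zero. Thus, a metrizable
group with a base of clopen sets need not even be countable-dimensional.
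Three problems of Sipacheva are thereby solved.
\end{abstract}

\maketitle

Every metrizable space satisfies the relations
$\ind X\le\operatorname{Ind}X=\dim X$, and the three dimensions agree if $X$
is separable. Roy~\cite{Roy} constructed a complete metric space with
$\ind X=0$ and $\dim X=1$, and simpler examples were found later (see,
e.g.,~\cite{Kul1}). The published examples with a wider gap that we know of
are due to Mr\'owka~\cite{Mro} and Kulesza~\cite{Kul2,Kul3}. They rely on
Mr\'owka's hypothesis $S(\aleph_0)$, whose consistency was derived from large
cardinals by Dougherty~\cite{Dou}.

For topological groups, the dimensions coincide more often than for spaces;
by Pasynkov's theorem, they do so in all locally compact groups (see the
survey~\cite{AvM}). The question of whether they coincide in metrizable groups
goes back to Mishchenko (1964) and is the subject of Sipacheva's
paper~\cite{Sip}. She showed that the subspaces of metrizable groups with
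$\ind G=0$ are precisely the spaces admitting a uniformity with a countable
clopen base. She also showed that this requirement is a serious one:
Kulesza's space from~\cite{Kul1} does not meet it. She proposed an
example\footnote{As printed, the space $\nu\mu_0(A)$ of~\cite[Section~2]{Sip}
is built from a countable set $A$. There are then only countably many basic
sets $U_n(\boldsymbol x,t)$, so the space is second countable and its
dimensions agree. None of our proofs depends on~\cite{Sip}.}
of a metrizable group with $\ind G=0<\dim G$ and asked how large the gap can
be and which values $\dim G$ can take when $\ind G=0$
\cite[Problem~6]{Sip}. Finally, she conjectured that a \emph{complete} metric
space contained in such a group has $\dim X=0$, at least when the group is the
free group of $X$ with the Graev metric \cite[Problems~3 and~4]{Sip}.

We prove, without additional set-theoretic assumptions, that
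\emph{$\ind G\le\dim G$ is the only relation between the dimensions of a
metrizable Abelian group} (Theorem~\ref{pairs}). Both conjectures fail in the
strongest way: \emph{there is a strongly infinite-dimensional complete metric
space whose free Abelian group with the Graev metric has $\ind=0$}
(Theorem~\ref{complete}). In particular, a complete metric space with a clopen
base need not be a countable union of finite-dimensional subspaces.

The first section contains a short proof of Sipacheva's criterion, in a form
which yields a Graev metric. In the second section, we associate with every
metric compactum $Z$ a complete metric space $X$ satisfying this criterion. In
the third section, we show that every neighborhood of $X$ in a natural ambient
space contains a copy of $Z$. The fourth section is devoted to the computation
of dimensions.

We freely use the basic theorems on the dimension $\dim$ of metrizable spaces
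\cite[Chapter~4]{Eng2}: the subspace, countable sum, addition, decomposition,
and enlargement theorems, the local character of the inequality $\dim\le n$,
and the fact that a space with a $\sigma$-discrete clopen base has
$\dim\le0$.

\section{Zero-Dimensional Graev Metrics}

Given a nonempty metric space $(X,d)$, we denote by $A_d(X)$ the group of all
formal sums $g=\sum_{i=1}^k(x_i-y_i)$, where $x_i,y_i\in X$, with the Graev
norm~\cite{Graev}
$$
\|g\|=\inf\Bigl\{\sum d(x_i,y_i):\ g=\sum(x_i-y_i)\Bigr\}.
$$
Clearly, for any $1$-Lipschitz function $f$ on $X$, we have
\begin{equation}\label{lip}
\Bigl|\sum m_if(x_i)\Bigr|\le\Bigl\|\sum m_ix_i\Bigr\|.
\end{equation}
For a fixed $x_0\in X$, the map $x\mapsto x-x_0$ embeds $X$ isometrically in
$A_d(X)$, and $A_d(X)$ is the free Abelian group of $X$ in the sense of Graev.
Uniformities are assumed to be separated, and entourages to be symmetric.

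\begin{thm}\label{graev}
If a uniformity on a nonempty set $X$ has a countable base of entourages
clopen in $X\times X$, then it is generated by a metric $d$ for which
$\ind A_d(X)=0$.
\end{thm}

As in~\cite[Section~1]{Sip}, we decompose a word by repeatedly splitting off a
closest pair of letters. This is the greedy matching algorithm
(cf.~\cite{RT}); for its behavior under concave costs, which we exploit, see
also~\cite{OS}.

Choose a base of clopen entourages $U_n$ with $U_0=X\times X$ and
$U_{n+1}\circ U_{n+1}\circ U_{n+1}\subset U_n$, and put
$q(x,y)=\inf\{2^{-n}:(x,y)\in U_n\}$. The function $q$ is locally constant off
the diagonal. By \cite[Theorem~8.1.10]{Eng1}, there is a metric $\rho$ such
that $q/2\le\rho\le q$. We set $d=\rho^{1/6}$.

A \emph{greedy step} applied to a word $\sum(x_i-y_i)$ deletes a positive
letter $x$ and a negative letter $y$ for which $q(x,y)$ is minimal; its
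\emph{cost} is $q(x,y)^{1/6}$. Let $\gamma(g)$ be the least total cost of
erasing a word representing $g$ by greedy steps. The choice of the word is
immaterial, because equal letters of opposite signs are deleted first and at no
cost.

\begin{lem}\label{greedy}
The function $\gamma$ is continuous on $A_d(X)$.
\end{lem}

\begin{proof}
Let $g=\sum_{i=1}^k(x_i-y_i)$ be an irreducible word (possibly, $k=0$), and
let $h=\sum(u_j-v_j)$. Suppose that $\varepsilon=\sum d(u_j,v_j)$ is so small
that, for all $i,j\le k$, we have $2\varepsilon<q(x_i,y_j)^{1/6}$ and
$q(x',y')=q(x_i,y_j)$ whenever $d(x',x_i)\le4\varepsilon$ and
$d(y',y_j)\le4\varepsilon$. It suffices to prove that
$\gamma(g)\le\gamma(g+h)\le\gamma(g)+4\varepsilon$.

While erasing the word $g+h$, we maintain the following structure. To each of
the $2k$ letters of $g$, one letter of the current word having the same sign is
\emph{anchored}. The remaining letters are divided into \emph{free pairs} of
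letters of opposite signs. Let $\Phi$ be the sum of the $d$-lengths of the free
pairs plus one fourth of the sum of the $d$-distances from the anchored letters
to their anchors. Initially, each letter of $g$ is anchored to itself, the free
pairs are $(u_j,v_j)$, and $\Phi=\varepsilon$.

Suppose that $\Phi\le\varepsilon$, there is a free pair, and a greedy step
deletes $x$ and $y$. A free pair has $q^{1/6}\le2\varepsilon$, so $x$ and $y$
cannot both be anchored. Let $s$ be the least $\rho$-length of a free pair
containing $x$ or $y$, and let $e=s^{1/6}$. Then $\rho(x,y)\le q(x,y)\le2s$,
and the cost of the step is at most $2e$. We restore the structure so that
$\Phi$ decreases by at least $e/2$.

If $x$ and $y$ form a free pair, there is nothing to do. If they belong to two
free pairs of $\rho$-lengths $s\le s'$, we join the two remaining letters. The
$d$-length of the new pair is at most
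$(s'+3s)^{1/6}\le(s')^{1/6}+\frac12s^{1/6}$. If one of $x$ and $y$ is anchored,
we pass its anchor to the remaining letter of the free pair. The distance to
this anchor grows by at most $(3s)^{1/6}\le2e$.

Thus, whatever greedy steps are made, the free pairs disappear at a total cost
of at most $4\varepsilon$. There remains a word $\sum(x_i'-y_i')$ whose letters
are within $4\varepsilon$ of their anchors. Since $q(x_i',y_j')=q(x_i,y_j)$ for
all $i$ and $j$, the greedy erasures of this word have the same costs as those
of $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{graev}]
We have $\gamma(0)=0$ and $\gamma(g)\ge\|g\|$, and $\gamma$ takes only
countably many values. For each $\theta>0$ not among these values,
$\{g:\gamma(g)<\theta\}$ is a clopen neighborhood of zero contained in the ball
of radius $\theta$.
\end{proof}

\begin{lem}\label{powers}
For any nonempty metric space $(X,d)$, $\dim A_d(X)\le\sup_k\dim X^k$.
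\end{lem}

\begin{proof}
Call $g=\sum m_ix_i$, where all $m_i\ne0$, \emph{$\delta$-separated} if
$d(x_i,x_j)\ge\delta$ for $i\ne j$. Suppose that $g$ and $g'=\sum m_j'x_j'$ are
$\delta$-separated and $\|g-g'\|<\delta/4$. Applying~\eqref{lip} to $g-g'$ and
to the distance from the set $\{x_j:j\ne i\}\cup\{x'_1,x'_2,\dots\}$, we see
that some $x'_j$ is within $\|g-g'\|$ of $x_i$. By symmetry, this gives a
bijection between the letters of $g$ and those of $g'$. Applying~\eqref{lip} to
the function $\min\{\delta/4,\max\{0,\delta/2-d(\cdot,x_i)\}\}$, we see that
the bijection preserves the coefficients.

Consequently, the $\delta$-separated elements with given coefficients
$m_1,\dots,m_k$ form a closed set locally homeomorphic to subspaces of $X^k$.
Countably many such sets cover $A_d(X)\setminus\{0\}$.
\end{proof}

\section{A Complete Space with Clopen Entourages}

This section and the next one are devoted to the following theorem.

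\begin{thm}\label{main}
For every nonempty metric compactum $Z$, there exist a complete metric space
$Y$, a closed subspace $X\subset Y$, and a continuous map
$\varphi\colon Y\to Z$ with the following properties:
\begin{enumerate}
\item[\upshape(a)] the metric uniformity of $X$ has a countable base of clopen
entourages;
\item[\upshape(b)] for any $k$ and any $T\subset Z^k$, the preimage of $T$ in
$X^k$ has dimension $\dim$ at most $\dim T$;
\item[\upshape(c)] for every open set $O\subset Y$ containing $X$, there is a
continuous map $s\colon Z\to O$ such that $\varphi\circ s=\mathrm{id}_Z$.
\end{enumerate}
\end{thm}

As in the examples of Kulesza and Mr\'owka, a point of $Y$ is a point of $Z$
furnished with discrete coordinates, each of which disappears on a closed set.
Two points will be close if they share the coordinates attached to a small open
subset of $Z$. The main such coordinate consists of closed sets which keep the
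point away from the boundary of this subset. The others guarantee that a limit
of close pairs which reaches the boundary shares the coordinates of another
small subset.

Let $r\le1$ be a metric on $Z$; we put $r(t,\varnothing)=1$. We shall choose
open sets $G_1,G_2,\ldots\subset Z$ and integers $n_1<n_2<\cdots$. To each
$t\in Z$ we assign the binary sequence whose $i$th term is $1$ if and only if
$t\in G_i$. A \emph{stratum of level $l$} is a nonempty set of all points with
given first $n_l$ terms; strata of different levels are regarded as different.
For strata of the same level, we write $\sigma\le\tau$ for the lexicographic
order and $\sigma\preceq\tau$ for the termwise order of the corresponding
finite sequences. Thus, $\sigma\prec\tau$ implies $\sigma<\tau$. We set
\begin{gather*}
C_\sigma=\bigcup_{\tau\le\sigma}\tau,\qquad
\St\sigma=\bigcup_{\tau\succeq\sigma}\tau,\qquad
D_\sigma=\{t:r(t,\sigma)<r(t,Z\setminus\St\sigma)\},\\
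B_\sigma=\{t:2r(t,\sigma)<r(t,Z\setminus\St\sigma)\},\qquad
W_\sigma=(\cl B_\sigma\setminus B_\sigma)\cap\St\sigma.
\end{gather*}
The \emph{star} $\St\sigma$ is open, being the intersection of those $G_i$,
$i\le n_l$, which contain $\sigma$. The set $C_\sigma$ is closed, because its
complement is the union of the stars of all $\tau>\sigma$. The sets $C_\sigma$
of all levels are linearly ordered by inclusion.

We choose the sets $G_i$ level by level, so that $G_1,\dots,G_{n_l}$ include a
cover of $Z$ by sets of diameter at most $2^{-l}$ and all the sets
$\St\sigma$, $B_\sigma$, and $D_\sigma$ of lower levels. Then the stars of
level $l$ have diameter at most $2^{-l}$.

\begin{rem}\label{geom}
(i) We have $\sigma\subset B_\sigma\subset D_\sigma\subset\St\sigma$ and
$W_\sigma\subset D_\sigma\setminus\sigma\subset Z\setminus C_\sigma$.

(ii) A point of $\cl B_\sigma$ outside $B_\sigma\cup W_\sigma$ lies in a
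stratum $\rho\prec\sigma$. Indeed, it is outside $\St\sigma$ and hence belongs
to $\cl\sigma$, so that the star of its stratum meets $\sigma$.

(iii) If $\sigma$ and $\tau$ are $\preceq$-incomparable strata of one level,
then $D_\sigma\cap D_\tau=\varnothing$. Indeed, each of them misses the star of
the other, so a common point $t$ would satisfy
$r(t,\sigma)<r(t,\tau)<r(t,\sigma)$.
\end{rem}

To each stratum $\sigma$ we attach finitely many symbols, called
\emph{coordinates}, with the following open \emph{domains}:
$$
\begin{array}{c|c|c|c|c}
\text{coordinate}&k_\sigma&a_\sigma&b_\sigma&p_{\sigma\tau}\ (\tau\succ\sigma)\\
\hline
\text{domain}&Z\setminus C_\sigma&B_\sigma&\St\sigma\setminus\sigma&
B_\tau\cap D_\sigma
\end{array}
$$
Their level is that of $\sigma$. We call $k_\sigma$ a \emph{number} and the
other coordinates the \emph{labels of $\sigma$}. A coordinate is
\emph{visible} at the points of its domain. By the choice of the $G_i$, if
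$\sigma$ meets the domain of a coordinate of lower level, then this domain
contains $\St\sigma$.

\begin{defn}
The \emph{context} of $\sigma$ consists of all coordinates of lower levels
visible on $\sigma$ and the numbers $k_\rho$ with $\rho<\sigma$. The
\emph{signature} of $\sigma$ consists of the context, the label $a_\sigma$, and
the labels $b_\rho$ with $\rho\prec\sigma$. The \emph{$\sigma$-lower}
coordinates are the numbers of all levels, the labels of lower levels, and the
labels of the strata $\tau\not\preceq\sigma$ of the same level as $\sigma$.
\end{defn}

The context is visible on all of $\St\sigma$, and the signature is visible on
all of $B_\sigma$.

A \emph{point} $x$ of a given family of coordinates consists of an element
$\varphi(x)\in Z$, \emph{over} which $x$ is said to lie, and a value $g(x)$ for
each coordinate $g$ of the family visible at $\varphi(x)$. Let
$h_g(x)=r(\varphi(x),Z\setminus\dom g)$. We put $\delta_g(x,y)=|h_g(x)-h_g(y)|$
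if $g(x)$ and $g(y)$ are defined and equal, and $\delta_g(x,y)=h_g(x)+h_g(y)$
otherwise; this is the usual hedgehog distance. Enumerating the coordinates as
$g_1,g_2,\dots$, we endow any set of points of one family with the metric
\begin{equation}\label{metric}
r(\varphi(x),\varphi(y))+\sum_i2^{-i}\delta_{g_i}(x,y).
\end{equation}
Thus, $x_j\to x$ if and only if $\varphi(x_j)\to\varphi(x)$ and, for each $g$
visible at $x$, we have $g(x_j)=g(x)$ for all large $j$.

Next, we specify the values of the coordinates. An \emph{address of $\sigma$}
is a sequence $u=(u_\rho)_{\rho\le\sigma}$ of positive integers. The address of
a point $x$ over $Z\setminus C_\sigma$ is $(k_\rho(x))_{\rho\le\sigma}$. We
order the addresses of all strata first by level. Within one level, $u$
precedes $u'$ if $u$ properly extends $u'$ or is smaller at the first place
where they differ. This is a well-ordering, since the addresses of one level
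have bounded length.

\begin{defn}
For an address $u$ of $\sigma$, let $Y_u$ be the space of all admissible points
of the family of $\sigma$-lower coordinates which lie over
$D_\sigma\setminus\sigma$ and have address $u$. Here a point $x$ is
\emph{admissible} if its numbers are positive integers and its labels have the
following form. For a label of $\tau$ visible at $x$, let
$v=(k_\rho(x))_{\rho<\tau}$, and let $vk$ denote $v$ followed by $k$. Then
\begin{itemize}
\item $a_\tau(x)$ is an infinite sequence $(E_k)_{k\ge1}$, where $E_k$ is a
closed subset of $Y_{vk}$;
\item $b_\tau(x)$ is a finite sequence $(E_k)_{k<k_\tau(x)}$ of the same kind;
\item $p_{\tau\rho}(x)$ is a closed subset of $Y_{vk}$ for $k=k_\tau(x)$.
\end{itemize}
\end{defn}

This is a legitimate recursion on $u$. Indeed, consider a $\sigma$-lower label
of a stratum $\tau$ of the same level as $\sigma$. If $\tau>\sigma$, then $vk$
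properly extends $u$. If $\tau<\sigma$, then $\tau$ and $\sigma$ are
$\preceq$-incomparable. By Remark~\ref{geom}(iii), the only label of $\tau$
which can be visible over $D_\sigma$ is $b_\tau$, and it involves only the
addresses $vk$ with $k<u_\tau$. In both cases, $vk$ precedes $u$.

Let $Y$ be the space of all admissible points of the family of all coordinates.
It is complete. Indeed, a Cauchy sequence projects to a sequence converging to
some $t\in Z$, and each coordinate visible at $t$ is eventually constant along
it. The limit is admissible, because the admissibility of a label depends only
on numbers visible wherever this label is. For $x\in Y$ over
$D_\sigma\setminus\sigma$ with address $u$, we denote by $\pi_\sigma(x)\in Y_u$
its restriction to the $\sigma$-lower coordinates.

\begin{defn}
Let $u$ be an address of $\sigma$, and let $\tau\succ\sigma$. For a point
$y\in Y_u$ over $B_\tau$, the \emph{index} $i_\tau(y)$ is the pair consisting
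of $\tau$ and the list of values at $y$ of the $\sigma$-lower coordinates in
the signature of $\tau$. We well-order all indices of points of $Y_u$ so that
indices with smaller $\tau$ come first. A point $y\in Y_u$ over $W_\sigma$ is
called a \emph{wall point}. It lies over a unique stratum $\tau\succ\sigma$,
and its \emph{index} $i(y)$ is defined to be $i_\tau(y)$.
\end{defn}

The space $X$ consists of the points $x\in Y$ satisfying the following
conditions for all $\sigma$. In them, $E_\sigma(x)$ denotes the
$k_\sigma(x)$th term of $a_\sigma(x)$.
\begin{enumerate}
\item[(K)] If $\varphi(x)\notin C_\sigma$, then
$r(\varphi(x),C_\sigma)\ge1/k_\sigma(x)$.
\item[(A$_\sigma$)] If $\varphi(x)\in B_\sigma\setminus\sigma$, then
$b_\sigma(x)$ is an initial segment of $a_\sigma(x)$, the set $E_\sigma(x)$
contains no wall points, and $\pi_\sigma(x)\in E_\sigma(x)$.
\item[(P$_\sigma$)] If $\tau\succ\sigma$ and
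$\varphi(x)\in B_\tau\cap D_\sigma$, then $p_{\sigma\tau}(x)$ contains no wall
points of index less than $i_\tau(\pi_\sigma(x))$. If, in addition,
$\varphi(x)\in B_\sigma$, then $E_\sigma(x)\subset p_{\sigma\tau}(x)$.
\end{enumerate}
Each condition defines a closed subset of $Y$, because the hypotheses are open,
the coordinates are locally constant, $\pi_\sigma$ is continuous, and
$E_\sigma(x)$ is closed. Hence $X$ is closed in $Y$.

Let $R_\sigma$ be the set of pairs of points of $X$ which lie over $B_\sigma$
and agree on the signature of $\sigma$. Let $U_l$ be the union of the sets
$R_\sigma$ over all strata of level $l$. Assertion (a) of Theorem~\ref{main}
follows from the next two lemmas.

\begin{lem}
The sets $U_l$ are open and form a base of the metric uniformity of $X$.
\end{lem}

\begin{proof}
Openness is obvious. Let $(x,y)\in R_\sigma$, where $\sigma$ has level $l$. A
coordinate $g$ of lower level either belongs to the context of $\sigma$ or is
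invisible on $\sigma$. In both cases, $\delta_g(x,y)\le2\cdot2^{-l}$. Hence the
supremum of the distance~\eqref{metric} on $U_l$ tends to zero as
$l\to\infty$.

Conversely, take $\eta>0$ such that every $\eta$-ball in $Z$ is contained in
some $B_\sigma$ of level $l$. If $B_\sigma$ contains the $\eta$-ball about
$\varphi(x)$, then $h_g(x)\ge\eta$ for all $g$ in the signature of $\sigma$.
There are only finitely many coordinates of levels at most $l$, so $U_l$
contains all sufficiently close pairs.
\end{proof}

\begin{lem}
The sets $U_l$ are closed in $X\times X$.
\end{lem}

\begin{proof}
Suppose that $(x_j,y_j)\in R_\sigma$, $x_j\to x$, and $y_j\to y$. Let $\rho$
and $\rho'$ be the strata of the level of $\sigma$ which contain $\varphi(x)$
and $\varphi(y)$, respectively.

\emph{Case 1\textup: one of $\rho$ and $\rho'$ is less than $\sigma$.} We may
assume that $\rho\le\rho'$. Then $\rho\prec\sigma$ by Remark~\ref{geom}(ii).
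By (K), $k_\rho(y_j)=k_\rho(x_j)\to\infty$. Thus, $k_\rho$ is invisible at $y$,
whence $\rho'=\rho$. The signature of $\rho$, except for $a_\rho$, is contained
in that of $\sigma$, so $x$ and $y$ agree on it. For large $j$, condition
(A$_\rho$) shows that both $a_\rho(x)=a_\rho(x_j)$ and $a_\rho(y)=a_\rho(y_j)$
begin with $b_\rho(x_j)=b_\rho(y_j)$. The length of this sequence tends to
infinity. Hence $a_\rho(x)=a_\rho(y)$ and $(x,y)\in R_\rho$.

\emph{Case 2\textup: both $\varphi(x)$ and $\varphi(y)$ lie in
$B_\sigma\cup W_\sigma$.} By Remark~\ref{geom}(ii), this is the only other
possibility. If both lie in $B_\sigma$, then $(x,y)\in R_\sigma$. Suppose that,
say, $\varphi(x)\in W_\sigma$. Let $k=k_\sigma(x)$, and let $E^j$ be the $k$th
term of $a_\sigma(x_j)=a_\sigma(y_j)$. For large $j$, the closed set $E^j$
contains $\pi_\sigma(x_j)$ and does not contain the wall point
$\pi_\sigma(x)=\lim\pi_\sigma(x_j)$. Therefore, the sequence $(E^j)$ is not
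eventually constant.

It follows that $a_\sigma$ is invisible at $y$, i.e., $\varphi(y)\in W_\sigma$.
It also follows that $k_\sigma(y)\le k$, for otherwise $E^j$ would eventually
be the $k$th term of $b_\sigma(y_j)=b_\sigma(y)$. By symmetry,
$k_\sigma(y)=k$. Thus, $x$ and $y$ have the same address, and
$b_\sigma(x)=b_\sigma(y)$ by (A$_\sigma$).

Let $P=p_{\sigma\rho'}(y)$. For large $j$, condition (P$_\sigma$) at $y_j$
gives $\pi_\sigma(x_j)\in E^j\subset P$. Hence $\pi_\sigma(x)\in P$, and
(P$_\sigma$) at $y$ gives $i(\pi_\sigma(x))\ge i(\pi_\sigma(y))$. By symmetry,
these indices are equal. This means that $\rho=\rho'$ and that $x$ and $y$
agree on the $\sigma$-lower part of the signature of $\rho$. The rest of this
signature consists of the labels $b_\tau$ with $\tau\preceq\sigma$, on which
$x$ and $y$ agree as well. Thus, $(x,y)\in R_\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\textup{(b)}]
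By the decomposition and addition theorems, it suffices to consider a
zero-dimensional $T$. Take a countable clopen base of $T$. Fix an element $V$
of this base and finitely many coordinates of the $k$ factors which are visible
on all of $V$. The values of these coordinates partition the preimage of $V$
into a discrete family of sets clopen in the preimage of $T$. There are
countably many such families, and their union is a base.
\end{proof}

\section{Sections in a Neighborhood of $X$}

Here we prove Theorem~\ref{main}(c). Fix an open set $O\supset X$ in $Y$. We
first choose the labels as functions of the numbers and then choose the
numbers. The choice of a label will depend on the choices made at higher
levels, so we need a well-founded relation along which to argue.

\begin{defn}
A \emph{node} is a pair $\nu=(\sigma,c)$, where $c$ is the list of values of
the context of $\sigma$ at some point of $Y$ over $\St\sigma$. The set of all
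points over $\St\sigma$ with these values is denoted by $Y(\nu)$. The node is
\emph{settled} if $O$ contains every point of $Y(\nu)$ which satisfies (K) for
all strata and (A$_\tau$) and (P$_\tau$) for all $\tau$ of lower levels. For
unsettled nodes $\nu=(\sigma,c)$ and $\nu'=(\sigma',c')$, we write
$\nu'\lhd\nu$ if $Y(\nu)\cap Y(\nu')\ne\varnothing$ and either
$\sigma'\prec\sigma$ or the level of $\sigma'$ is higher than that of $\sigma$.
\end{defn}

\begin{lem}\label{wf}
The relation $\lhd$ is well-founded.
\end{lem}

\begin{proof}
Suppose that $\nu_1\rhd\nu_2\rhd\cdots$, where $\nu_j=(\sigma_j,c_j)$. The
levels of the $\sigma_j$ are nondecreasing and tend to infinity. The stars
$\St\sigma_j$ of any one level $l$ increase with $j$, so they lie in a set of
diameter at most $2^{-l}$. Moreover, consecutive stars intersect. Hence there
is a point $t\in Z$ each neighborhood of which contains almost all
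$\St\sigma_j$.

Let $x_j\in Y(\nu_j)\setminus O$ witness that $\nu_j$ is unsettled. A
coordinate $g$ visible at $t$ belongs to the context of $\sigma_j$ for all
large $j$. For these $j$, we have $g(x_j)=g(x_{j+1})$, because $Y(\nu_j)$ meets
$Y(\nu_{j+1})$. Thus, $(x_j)$ converges to a point $x\in Y\setminus O$. Each of
the closed conditions defining $X$ holds for almost all $x_j$. Hence $x\in X$,
which is a contradiction.
\end{proof}

\begin{defn}
Let $\nu=(\sigma,c)$ be a node, and let $v$ be the sequence of values of
$k_\rho$, $\rho<\sigma$, in $c$. A \emph{rule} for $\nu$ consists of closed
sets $E_k\subset P_{k,i}\subset Y_{vk}$, given for all $k\ge1$ and all indices
$i$ of $Y_{vk}$, such that $E_k$ contains no wall points and $P_{k,i}$ contains
no wall points of index less than $i$. A point $x\in Y(\nu)$ \emph{obeys} this
rule if
$$
a_\sigma(x)=(E_k)_{k\ge1},\qquad
b_\sigma(x)=(E_k)_{k<k_\sigma(x)},\qquad
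p_{\sigma\tau}(x)=P_{k_\sigma(x),\,i_\tau(\pi_\sigma(x))}
$$
whenever these labels are visible at $x$.
\end{defn}

\begin{rem}\label{fill}
The value prescribed by a rule for $a_\sigma$ or $b_\sigma$ is determined by
the context of $\sigma$ and, in the case of $b_\sigma$, by $k_\sigma$. The
value prescribed for $p_{\sigma\tau}$ depends, in addition, on the signature of
$\tau$. In each case, these are finitely many coordinates of the same or lower
levels, and they are visible wherever the label in question is. Thus, missing
labels can be filled in according to given rules level by level, the labels $a$
and $b$ of each level being filled in before the labels $p$.
\end{rem}

Suppose that the relevant nodes have been assigned rules. We say that $x$ is
\emph{$\sigma$-regular} if it obeys the rules of all nodes $\nu'=(\sigma',c')$
such that $x\in Y(\nu')$ and either $\sigma'\preceq\sigma$ or $\sigma'$ has
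higher level than $\sigma$. We say that a point $x$ over
$D_\sigma\setminus\sigma$ is \emph{$\sigma$-sound} if it satisfies (K) for all
strata and (A$_\tau$) and (P$_\tau$) for all $\tau\succ\sigma$ and all $\tau$
of lower levels. Soundness involves only $\sigma$-lower coordinates, so it
defines a closed subset of each $Y_u$, where $u$ is an address of $\sigma$.

\begin{rem}\label{first}
Let $x\in Y\setminus X$ satisfy (K) for all strata. Among the strata $\sigma$
for which (A$_\sigma$) or (P$_\sigma$) fails at $x$, take those of the least
level, and among them take a $\preceq$-maximal one. We call it a \emph{first
failure} of $x$. Then $x$ lies over $D_\sigma\setminus\sigma$ and is
$\sigma$-sound. If $x$ obeys a rule for its node at $\sigma$, then the only
requirement which can fail is the last one in (A$_\sigma$). That is,
$\varphi(x)\in B_\sigma\setminus\sigma$ and $\pi_\sigma(x)\notin E_\sigma(x)$.
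\end{rem}

\begin{lem}\label{rules}
Rules can be assigned to all nodes so that, for every node $\nu=(\sigma,c)$,
\begin{enumerate}
\item[$(*_\nu)$] if $x\in Y(\nu)$ lies over $B_\sigma\setminus\sigma$, is
$\sigma$-regular and $\sigma$-sound, and satisfies
$\pi_\sigma(x)\notin E_\sigma(x)$, then $x\in O$.
\end{enumerate}
\end{lem}

\begin{proof}
To each settled node we assign the rule consisting of empty sets; then
$(*_\nu)$ holds by the definition of a settled node. For unsettled nodes, we
use recursion on $\lhd$. Let $\nu=(\sigma,c)$ be unsettled. Every node other
than $\nu$ which occurs in the definition of $\sigma$-regularity for a point of
$Y(\nu)$ is settled or $\lhd$-precedes $\nu$. So it already has a rule
satisfying the corresponding condition $(*)$.

We construct the rule for $\nu$ by induction on $k$. Suppose that
$E_1,\dots,E_{k-1}$ are defined. Let $F$ be the closed set of all
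$\sigma$-sound points of $Y_{vk}$ at which the context of $\sigma$ has the
values $c$. By transfinite induction on the index, we shall assign to each wall
point $y\in F$ an open neighborhood $N_y$ in $Y_{vk}$, and we shall put
\begin{align*}
P_{k,i}&=F\setminus\bigcup\{N_y:y\in F\text{ is a wall point and }i(y)<i\},\\
E_k&=F\setminus\bigcup\{N_y:y\in F\text{ is a wall point}\}.
\end{align*}
Clearly, this gives a rule.

Let $y\in F$ be a wall point, and suppose that the neighborhoods are chosen for
all wall points of smaller index. Then the sets $P_{k,i}$ with $i\le i(y)$ are
known. The label $a_\sigma$ is invisible at $y$. If $p_{\sigma\tau}$ is visible
at $y$, then $\varphi(y)\in\St\tau$, and hence $i_\tau(y)\le i(y)$. Thus, the
part of the rule constructed so far prescribes all labels of $\sigma$ visible
at $y$. Using Remark~\ref{fill}, we extend $y$ to a $\sigma$-regular point
$\hat y\in Y(\nu)$.

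We claim that $\hat y\in O$. This is clear if $\hat y\in X$. Otherwise, let
$\sigma'$ be a first failure of $\hat y$. The point $\hat y$ is $\sigma$-sound
and satisfies (P$_\sigma$) and, vacuously, (A$_\sigma$). So the level of
$\sigma'$ is not lower than that of $\sigma$, and $\sigma'\not\succeq\sigma$.
If the levels are equal, then $\sigma'\prec\sigma$ by Remark~\ref{geom}(iii),
because $\varphi(y)\in D_\sigma\cap D_{\sigma'}$. In any case, $\hat y$ is
$\sigma'$-regular, and its node $\nu'$ at $\sigma'$ satisfies $(*_{\nu'})$.
Hence $\hat y\in O$ by Remark~\ref{first}.

Choose $\varepsilon>0$ and a level $m$ not lower than that of $\sigma$ with the
following two properties. First, the coordinates of levels at most $m$ visible
at $\hat y$ are visible on the $\varepsilon$-ball about $\varphi(y)$. Second,
$O$ contains every point over this ball which agrees with $\hat y$ on these
coordinates. Let $N_y$ be the set of points of $Y_{vk}$ which lie over this
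ball and agree with $y$ on all $\sigma$-lower coordinates of levels at most $m$
visible at $y$. This completes the construction.

To verify $(*_\nu)$, take a point $x$ as in this condition and put
$k=k_\sigma(x)$. Then $\pi_\sigma(x)\in F\setminus E_k$, so
$\pi_\sigma(x)\in N_y$ for some wall point $y\in F$. Both $x$ and $\hat y$ are
$\sigma$-regular. By induction in the order of filling described in
Remark~\ref{fill}, they agree on all coordinates of levels at most $m$ visible
at $\hat y$. Hence $x\in O$.
\end{proof}

Let $Y_0$ be the space of points of the family consisting of the numbers alone.
Filling in all labels by the rules of Lemma~\ref{rules}, we obtain a map
$S\colon Y_0\to Y$ commuting with $\varphi$. It is continuous by
Remark~\ref{fill}. The point $S(y)$ is $\sigma$-regular for every $\sigma$.
Therefore, by Remark~\ref{first} and Lemma~\ref{rules}, the open set
$O_0=S^{-1}(O)$ contains all points of $Y_0$ satisfying (K) for all strata. The
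following lemma completes the proof of Theorem~\ref{main}. Its idea is that of
the leftmost-point selections used in the classical constructions of totally
disconnected spaces of large dimension.

\begin{lem}
There is a continuous map $s_0\colon Z\to O_0$ such that
$\varphi\circ s_0=\mathrm{id}_Z$.
\end{lem}

\begin{proof}
Let $\kappa$ be a partial function from the set of strata to the positive
integers. A point $y\in Y_0$ \emph{follows} $\kappa$ if
$k_\sigma(y)=\kappa(\sigma)$ whenever both sides are defined. Call $t\in Z$
\emph{safe} for $\kappa$ if $O_0$ contains all points over $t$ which follow
$\kappa$. Safety is preserved under extensions of $\kappa$. By Zorn's lemma,
there is a maximal $\kappa$ with the following property: if
$\sigma\in\dom\kappa$ and $r(t,C_\sigma)<1/\kappa(\sigma)$, then $t$ is safe
for $\kappa$.

Let $C=\bigcap\{C_\sigma:\sigma\notin\dom\kappa\}$ (so $C=Z$ if $\kappa$ is
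total), and let $t\in C$. All numbers visible at $t$ are prescribed by
$\kappa$, so exactly one point $s_0(t)$ over $t$ follows $\kappa$. Either this
point satisfies (K) for all strata or $t$ is safe by the property of $\kappa$.
In both cases, $s_0(t)\in O_0$. Since $O_0$ is open, a whole neighborhood of
$t$ consists of safe points.

Suppose that $\kappa$ is not total. The sets $C_\sigma$ are compact and
linearly ordered by inclusion. Hence there are $\sigma\notin\dom\kappa$ and $N$
such that all points within $1/N$ of $C_\sigma$ are safe. Setting
$\kappa(\sigma)=N$, we contradict maximality. Thus, $\kappa$ is total and
$C=Z$, and $s_0$ is obviously continuous.
\end{proof}

\section{Metrizable Groups with Prescribed Dimensions}

Recall that a family of pairs of disjoint closed sets is \emph{essential} if
any partitions between these pairs have a common point. A metrizable space has
$\dim\ge n$ if and only if it has an essential family of $n$ pairs. It is
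\emph{strongly infinite-dimensional} if it has an infinite essential sequence
of pairs; such a space is not a countable union of finite-dimensional
subspaces. The pairs of opposite faces of the cube $I^n$, where $n\le\omega$,
form an essential family (see~\cite{Eng2}).

\begin{thm}\label{complete}
For each $n\in\{1,2,\dots,\infty\}$, there exists a complete metric space
$(X,d)$ such that $\dim X=n$ and $\ind A_d(X)=0$. For $n=\infty$, both $X$ and
the group $A_d(X)$ can be made strongly infinite-dimensional.
\end{thm}

\begin{proof}
Apply Theorem~\ref{main} to $Z=I^n$ (to the Hilbert cube if $n=\infty$). By (a)
and Theorem~\ref{graev}, the complete uniformity of $X$ is generated by a
metric $d$ with $\ind A_d(X)=0$. By (b), $\dim X\le n$.

Let $F_i^-$ and $F_i^+$ be the opposite faces of $Z$. Suppose that there are
partitions $L_i$ in $X$ between their preimages with
$\bigcap_iL_i=\varnothing$. Take continuous functions $f_i\colon X\to[-1,1]$
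which equal $\pm1$ over $F_i^\pm$ and vanish only on $L_i$. Since $X$ is closed
in $Y$, they extend to continuous functions on $Y$ equal to $\pm1$ over
$F_i^\pm$. The set $O=Y\setminus\bigcap_if_i^{-1}(0)$ is open and contains $X$.
For the map $s$ provided by (c), the sets $(f_i\circ s)^{-1}(0)$ are partitions
between the opposite faces of $Z$ with empty intersection, which is impossible.

Thus, the preimages of the faces form an essential family in $X$. Being
complete, $X$ is closed in $A_d(X)$, so this family is essential in $A_d(X)$ as
well.
\end{proof}

To obtain a group of a given finite dimension, we have to control all finite
powers of the generating space. We use the following variant of the example of
Anderson and Keisler~\cite{AK}; the proof is theirs.

\begin{lem}\label{ak}
For each $n\ge0$, there is a set $M\subset I^{n+1}$ which meets every Cantor
set in $I^{n+1}$ and satisfies $\dim M^k\le n$ for all $k$.
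\end{lem}

\begin{proof}
For each $k$, take a linear coordinate system in $(\mathbb R^{n+1})^k$ given by
a matrix with algebraically independent entries. The points having at most $n$
rational coordinates in this system form an $n$-dimensional set (the N\"obeling
space). Its complement is the union of the solution sets of countably many
equations $\sum_{i\le k}A_iz_i=b$. Here the $A_i$ are square matrices of order
$n+1$, and the sum of any nonempty subfamily of them is invertible.

Enumerate the Cantor sets in $I^{n+1}$ in type $2^\omega$, and choose a point
from each in turn so that no tuple of chosen points satisfies any of these
equations. Given an equation, the nonempty set of places occupied by the new
point, and the earlier points occupying the other places, at most one point is
forbidden. So fewer than $2^\omega$ points are forbidden at each step, and the
choice is possible.
\end{proof}

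\begin{lem}\label{exact}
Let $X$ be the space given by Theorem~\ref{main} for $Z=I^{n+1}$, let $M$ be as
in Lemma~\ref{ak}, and let $X'=X\cap\varphi^{-1}(M)$. Then $\dim(X')^k=n$ for
all $k\ge1$.
\end{lem}

\begin{proof}
The inequality $\dim(X')^k\le n$ follows from Theorem~\ref{main}(b). It remains
to show that $\dim X'\ge n$.

First, we prove that $\dim F\le0$ for any closed set $F\subset X$ disjoint from
$X'$. Let $V$ be the union of all relatively open subsets of $F$ with
$\dim\le0$; then $\dim V\le0$. Suppose that $F^*=F\setminus V$ is nonempty. If
$G$ is open in $F$ and $\varphi$ is constant on $G\cap F^*$, then
$\dim(G\cap F^*)\le0$ by Theorem~\ref{main}(b). Hence $\dim G\le0$ by the
countable sum theorem, and $G\subset V$. Thus, $\varphi$ is not constant on any
nonempty open subset of the complete space $F^*$. The usual dyadic construction
now gives a Cantor set in $F^*$ on which $\varphi$ is one-to-one. Its image
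meets $M$, contrary to the choice of $F$. So $F=V$.

By the enlargement theorem, $X'$ is contained in a $G_\delta$-set $H\subset X$
with $\dim H=\dim X'$. By the above and the countable sum theorem,
$\dim(X\setminus H)\le0$. We saw in the proof of Theorem~\ref{complete} that
$\dim X=n+1$. Therefore, the addition theorem gives $n+1\le\dim X'+1$.
\end{proof}

\begin{thm}\label{pairs}
Whenever $0\le m\le n\le\infty$, there exists a metrizable Abelian group $G$
with $\ind G=m$ and $\dim G=n$.
\end{thm}

\begin{proof}
Let $m=0$. For $n=\infty$, the required group $G_\infty$ is given by
Theorem~\ref{complete}. For finite $n$, take the space $X'$ of
Lemma~\ref{exact}. Its uniformity has a countable clopen base, so
Theorem~\ref{graev} gives a metric $d$ for which the group $G_n=A_d(X')$ has
$\ind G_n=0$. This group contains $X'$, and hence $\dim G_n=n$ by
Lemmas~\ref{powers} and~\ref{exact}.

For $0<m<\infty$, put $G=G_{n-m}\times\mathbb R^m$. Multiplication by a
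nonempty space with a clopen base does not change $\ind$, as is seen by
induction on $\ind$. So $\ind G=m$. By Morita's theorem~\cite{Mor},
$\dim(P\times\mathbb R^m)=\dim P+m$ for every nonempty paracompact space $P$.
So $\dim G=n$. Finally, for $m=\infty$, we take $G=\mathbb R^\omega$.
\end{proof}

\section{Concluding Remarks}

Theorem~\ref{pairs} answers both parts of Problem~6 of~\cite{Sip}.
Theorem~\ref{complete} gives negative answers to Problem~3 and to the Abelian
version of Problem~4. Theorem~\ref{graev} shows that the Abelian version of
Problem~1 has a positive answer if the metric may be replaced by a uniformly
equivalent one.

The spaces in Theorem~\ref{complete} are complete, but the groups which they
generate are not. The proof of Lemma~\ref{greedy} uses the finiteness of words
and says nothing about the completions of these groups. Thus, we have not
solved Problem~2 of~\cite{Sip}, which asks for a complete metric group with
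$\ind G\ne\dim G$. Its most interesting case is the following.

\begin{prob}
Does $\ind G=0$ imply $\dim G=0$ for completely metrizable groups?
\end{prob}

Our examples are very large, since the construction of the spaces $Y_u$
iterates the power set operation along an infinite well-ordering.

\begin{prob}
What is the least weight of a strongly infinite-dimensional metrizable group,
or space, with a base of clopen sets?
\end{prob}

\end{document}
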